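\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.5\baselineskip plus 2pt minus 1pt,indent=0pt]{parskip}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\val}{val}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calU}{\mathcal U}

\title{Tur\'an densities of single hypergraphs\\ have only one gap in large uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
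The Tur\'an density of an $r$-graph is either $0$ or at least $r!/r^r$. We prove that, for every sufficiently large $r$, this is the only gap: the Tur\'an densities of single $r$-graphs are dense in $[r!/r^r,1]$. This settles the jump problem for one forbidden hypergraph in large uniformity, and shows that there the Baber--Talbot hierarchy of Tur\'an densities collapses after taking closures. The forbidden hypergraphs are categorical products, following an idea of Li and Liu.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} is a collection of $r$-subsets, called edges, of a vertex set. For a family $\calF$ of $r$-graphs, let $\ex(n,\calF)$ be the largest size of an $n$-vertex $r$-graph with no subgraph in $\calF$, and let
\[
 \pi(\calF)=\lim_{n\to\infty}\ex(n,\calF)/\tbinom nr
\]
be its \emph{Tur\'an density}. Let $\Pi^{(r)}_t$, $\Pi^{(r)}_{\rm fin}$ and $\Pi^{(r)}_\infty$ be the sets of Tur\'an densities of nonempty families with at most $t$ members, of nonempty finite families, and of arbitrary families, respectively. Then
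\begin{equation}\label{eq:chain}
 \Pi^{(r)}_1\subseteq\Pi^{(r)}_2\subseteq\dots\subseteq\Pi^{(r)}_{\rm fin}\subseteq\Pi^{(r)}_\infty .
\end{equation}

For $r=2$, the values below $1$ are $0,\frac12,\frac23,\dots$ \cite{ES,ESim}, so each is followed by a gap. Erd\H{o}s \cite{Erdos} showed that $\Pi_\infty^{(r)}$ misses $(0,r!/r^r)$ for every $r$. He conjectured that every $\alpha\in[0,1)$ is a \emph{jump}, meaning that some interval $(\alpha,\alpha+c)$ contains no Tur\'an density, and he singled out the case $\alpha=r!/r^r$.

Frankl and R\"odl \cite{FR} found the first non-jumps. Frankl, Peng, R\"odl and Talbot \cite{FPRT} showed that $\frac52r!/r^r$ is one for all $r\ge3$, whereas Baber and Talbot \cite{BTjump} found intervals of jumps above $2/9$ for $r=3$. Recently, Liu and Mubayi \cite{LM} proved that $4/9$ is a non-jump for $3$-graphs, Liu and Pikhurko \cite{LP} proved that $\Pi_\infty^{(r)}$ contains an interval $[1-\delta_r,1]$, and Gillott and Randall Shaw \cite{GRS} studied which constant multiples of $r!/r^r$ are non-jumps for large $r$.

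These results concern families, and a non-jump for families need not be approached by densities of single $r$-graphs. Baber and Talbot \cite{BTnew} asked which inclusions in \eqref{eq:chain} are strict. Pikhurko \cite{Pik} proved that $\Pi^{(r)}_\infty$ is closed and, for $r\ge3$, uncountable, so the last inclusion is strict. At the other end, Conlon and Sch\"ulke \cite{CS1,CS2} showed that $\Pi_1^{(r)}$ has infinitely many accumulation points for $r\ge3$. Further results on single forbidden hypergraphs appear in \cite{ADLY,LLturing,XY}. We determine the closure of $\Pi_1^{(r)}$ for large $r$.

\begin{theorem}\label{thm:main}
There is $r_0$ such that, for every $r\ge r_0$,
\[
 \overline{\Pi_1^{(r)}}=\{0\}\cup\big[r!/r^r,\,1\big].
\]
In particular, all the sets in \eqref{eq:chain} have the same closure.
\end{theorem}

At the value singled out by Erd\H{o}s, the uniformity is explicit.

\begin{theorem}\label{thm:bottom}
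There is $c>1$ such that, for every $r\ge85$, the set $\Pi_1^{(r)}$ is dense in $[r!/r^r,\,c\,r!/r^r]$.
\end{theorem}

We do not decide whether $\Pi_1^{(r)}=\Pi_{\rm fin}^{(r)}$, and we prove nothing for small $r$. Theorem~\ref{thm:main} also determines $\Pi_\infty^{(r)}$, but we claim novelty only for the statements about single $r$-graphs: the bibliography of \cite{LLuniform} lists a work entitled \emph{The complete structure of possible Tur\'an densities in large uniformities}, which we have not seen.

Our starting point is the construction by Li and Liu \cite{LL} of a single $3$-graph with infinite stability number. They replace a forbidden family by its categorical product. The upper bound on the density is then inherited, and the work lies in showing that the product has no homomorphism to the intended constructions. We apply this to the product of \emph{all} $r$-graphs of a given order whose Lagrangian exceeds a given value.

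Two kinds of constructions are needed. For small densities, we extend the cut templates of \cite{LL}, which come from the crossed blowups of \cite{HLLMZ}, so that each vertex both selects cuts and is separated by cuts. This lets us impose linear inequalities on the vertex weights and tune the Lagrangian. For large densities, we attach these objects to subgraphs of a clique, and recover one factor of the product with a theorem of Greenwell and Lov\'asz. Related arguments that recover a factor from a product appear in \cite{LLturing,XY}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $r\ge3$. Forbidden hypergraphs and factors of products are finite, but our constructions may be infinite. We write $G\to H$ if there is a \emph{homomorphism} from $G$ to $H$, that is, a vertex map taking edges onto edges. The \emph{categorical product} $G\times G'$ has vertex set $V(G)\times V(G')$, and its edges are the $r$-sets that project onto an edge in both coordinates. The \emph{shadow} of $G$ is the graph of pairs covered by edges. We call $G$ \emph{connected} if it has an edge and its shadow is connected.

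A \emph{weighting} is a probability distribution with finite support. The normalized \emph{Lagrangian} $\Lambda(G)$ is the supremum, over weightings of $V(G)$, of the probability that $r$ independent samples form an edge. If $G\to H$, then $\Lambda(G)\le\Lambda(H)$. If $F\nrightarrow H$, then blowups of finite subgraphs of $H$ show that $\pi(F)\ge\Lambda(H)$. Put
\[
 \lambda_T=\Lambda(K_T^r)=\prod_{i=1}^{r-1}\Big(1-\frac iT\Big).
\]

We use three classical results.
\begin{itemize}
\item If $F\to G$ for every $G$ in a finite family $\calG$, then $\pi(F)\le\pi(\calG)$. This follows from the blowup theorem of Brown and Simonovits \cite{BS}.
\item In a weighted $K_T$-free graph with $T>r$, the probability that $r$ independent samples are pairwise adjacent is at most $\lambda_{T-1}$. This is Zykov's theorem \cite{Zykov} applied to blowups.
\item For $T\ge3$, every proper $T$-colouring of a categorical power of the graph $K_T$ depends on only one coordinate. This is due to Greenwell and Lov\'asz \cite{GL}.
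\end{itemize}

\begin{definition}
An $r$-graph $H$ is \emph{tame} if $G_1\times\dots\times G_h\to H$ always implies that $\Lambda(G_i)\le\Lambda(H)$ for some $i$.
\end{definition}

\begin{lemma}\label{lem:tame}
If $H$ is tame and $\Lambda(H)<1$, then $\Lambda(H)\in\overline{\Pi_1^{(r)}}$.
\end{lemma}

\begin{proof}
For large $n$, let $\calG_n$ be the nonempty family of $r$-graphs $G$ on $[n]$ with $\Lambda(G)>\Lambda(H)$, and let $F_n$ be their product. By tameness, $F_n\nrightarrow H$. In a $\calG_n$-free $r$-graph, any $n$ vertices span at most $\Lambda(H)n^r/r!$ edges. Averaging, and using the projections of $F_n$, we get
\[
 \Lambda(H)\le\pi(F_n)\le\pi(\calG_n)\le\Lambda(H)/\lambda_n .
\]
Now let $n\to\infty$.
\end{proof}

A set $U\subseteq V(G)$ is \emph{exact} if there is $z$ with $0<z<r$ such that $|e\cap U|=z$ for every edge $e$. It is a \emph{transversal} if $z=1$. The next lemma extends the row--column dichotomy of \cite{LL}.

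\begin{lemma}\label{lem:exact}
Let $G$ and $G'$ be connected. Every exact set of $G\times G'$ is the preimage of an exact set of one factor. Disjoint exact sets come from the same factor.
\end{lemma}

\begin{proof}
For $e\in G$ and $e'\in G'$, let $M$ be the indicator matrix of the set on $e\times e'$. All permutation diagonals have sum $z$, so $M_{xy}-M_{xy'}=M_{x'y}-M_{x'y'}$ for all $x,x',y,y'$. If some row is nonconstant, this forces a column of ones, and then all columns are constant. Hence either all rows or all columns are constant, and not both, as $0<z<r$.

Any one row or column shows which case holds. Replacing $e$ or $e'$ by an edge that meets it therefore preserves the case. By connectivity the case is the same for all $e,e'$, and the indicator depends on one coordinate. Finally, preimages of nonempty sets from different factors intersect.
\end{proof}

\section{Cut systems and small densities}\label{sec:small}

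\subsection{Cut systems}

A \emph{cut system} is a $k$-graph $C$ whose vertices are partitioned into $k/2$ \emph{sorts}, with two properties. First, every edge has two vertices in each sort. Second, after fixing a pair in each sort but one, the pairs in the remaining sort that complete an edge form a vertex-disjoint union of complete bipartite graphs. If $\mu$ restricts to a weighting on each sort, put
\[
 \val(\mu)=\sum_{e\in C}\prod_{v\in e}2\mu(v),
 \qquad
 \val(C)=\sup_\mu\val(\mu).
\]

The \emph{join} of vertex-disjoint hypergraphs consists of all unions of one edge from each. A join of cut systems is a cut system, and the values multiply. Let $K^z$ be the complete $z$-graph on an infinite set. A \emph{padded system} is the join $J$ of a cut system $C$ with $K^{z_1},\dots,K^{z_h}$, where $h\ge1$ and all $z_i\ge1$. We regard the $h$ added vertex sets as sorts too. If $J$ is $r$-uniform, then optimizing the total weights of the sorts by the AM--GM inequality gives
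\begin{equation}\label{eq:padded}
 \Lambda(J)=\val(C)\,\frac{r!}{r^r}\prod_{i=1}^h\frac{z_i^{z_i}}{z_i!}.
\end{equation}

\begin{proposition}\label{prop:mult}
Let $J$ be a padded system, let $G,G'$ be connected, and let $\phi:G\times G'\to J$ be a homomorphism. Then, possibly after exchanging the factors, there is a homomorphism $\psi:G\to J$ such that $\psi(v)$ and $\phi(v,u)$ lie in the same sort for all $v,u$. In particular, $J$ is tame.
\end{proposition}

\begin{proof}
The preimages of the sorts are disjoint exact sets. By Lemma~\ref{lem:exact}, we may assume that the sort of $\phi(v,u)$ depends only on $v$, and we call it the sort of $v$. Identify one edge of $G'$ with $[r]$, and number the sorts of $C$ by $1,\dots,k/2$. Put $\psi(v)=\phi(v,g)$ if $v$ has sort $g$. Map the remaining vertices injectively into their sorts.

Fix an edge of $G$, and let $u_g,v_g$ be its vertices of sort $g$. We prove the following by induction on $t=0,\dots,k/2$. Give both $u_g$ and $v_g$ the second coordinate $g$ for $g\le t$, and give the vertices $u_g,v_g$ with $g>t$ any distinct second coordinates in $\{t+1,\dots,r\}$. Then the $k$ images under $\phi$ form an edge of $C$.

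The case $t=0$ holds because $\phi$ is a homomorphism. For $t\ge1$, there are $r-k+t\ge2$ unused coordinates in $\{t+1,\dots,r\}$; let $i,i'$ be two of them. By induction,
\[
 \phi(u_t,t),\quad\phi(v_t,i),\quad\phi(u_t,i'),\quad\phi(v_t,t)
\]
is a walk in the graph of pairs that complete the other $k-2$ images to an edge. In a disjoint union of complete bipartite graphs, the ends of a walk of length three are adjacent. This completes the induction, and the case $t=k/2$ shows that $\psi$ is a homomorphism.

By passing to connected components, we see that $G\nrightarrow J$ and $G'\nrightarrow J$ imply $G\times G'\nrightarrow J$ for all $G,G'$. Tameness follows by induction on the number of factors.
\end{proof}

\subsection{An interval of values}

For each finite set $A\subseteq\{3,4,\dots\}$, we define an $84$-uniform cut system $C_A$ with sorts $D_1,\dots,D_{40}$, $X_0$ and $X_1$. Its main edges penalize weightings in which a sequence $w_2,w_3,\dots$ fails to decay geometrically. Each $i\in A$ earns a bonus proportional to $(w_iw_{i+1})^2$.

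Let $D_h=\{0_h,1_h,*_h\}$. A vertex of $X_p$ consists of
\begin{itemize}
\item a \emph{role}, which is either \emph{idle} or an integer $i\ge0$ with $i\equiv p\pmod2$;
\item a bit;
\item vectors $\omega^*$ and $\omega^i$ in $\{\pm1\}^{64}$, for all $i\ge0$ with $i\not\equiv p\pmod 2$.
\end{itemize}
All such records are allowed, subject to the following bounds on coordinate sums:
\begin{equation}\label{eq:sums}
 \sum_s\omega^*_s\ge
 \begin{cases}64&\text{in roles }2,3,\\-2&\text{otherwise,}\end{cases}
 \qquad
 \sum_s\omega^i_s\ge
 \begin{cases}8&\text{in role }i+1,\\-6&\text{in role }i-1,\\0&\text{otherwise}\end{cases}
 \quad(i\ge3).
\end{equation}

Identify $\{0,1\}^8$ with the set of \emph{tests} $(p,s,d)\in\{0,1\}\times[64]\times\{1,2\}$. A \emph{main edge} contains, for every $h$, the vertex $*_h$ and one of $0_h,1_h$. The first eight choices specify a test $(p,s,d)$. In $X_p$, the edge contains an idle vertex and a vertex of some role $i\ge0$. In $X_{1-p}$, it contains two vertices that differ in $\omega^i_s$ if $d=1$, and in $\omega^*_s$ if $d=2$.

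A \emph{bonus edge} contains $0_h$ and $1_h$ for every $h$. For some $i\in A$, it also contains two vertices of role $i$ with different bits and two vertices of role $i+1$ with different bits.

Let $C_A$ consist of all main and bonus edges. This is a cut system. Indeed, the pairs completing an edge in $D_h$ form a star. In $X_0$ or $X_1$, they form a complete bipartite graph for main edges, and at most two disjoint complete bipartite graphs for bonus edges. Write $V(A)=\val(C_A)$. A single edge shows that $V(A)\ge1$.

Consider a weighting $\mu$ of the sorts. Making the bits and the vectors $\omega^0,\omega^1,\omega^2$ uniform and independent of everything else does not decrease $\val(\mu)$, so we always do this. Let $\sigma_p$ be the weight of the idle vertices of $X_p$, let $w_i$ be the weight of role $i$, and put $q_i=w_iw_{i+1}$. Let $m_{i,s}$ be the mean of $\omega_s^i$, and let $m^*_{p,s}$ be the mean of $\omega_s^*$ on $X_p$. Put
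\[
 z_h=\mu(0_h)+\mu(1_h),\qquad M=\prod_h4z_h(1-z_h),\qquad E=\prod_h4\mu(0_h)\mu(1_h).
\]
We may assume that all $z_h>0$. Let $\tau_\xi$ be the probability of the test $\xi$ when each choice between $0_h$ and $1_h$ is made in proportion to $\mu$. Then
\begin{equation}\label{eq:value}
 \val(\mu)=M\sum_\xi\tau_\xi a_\xi+E\sum_{i\in A}q_i^2,
\end{equation}
where
\[
 a_{(p,s,1)}=4\sigma_p\sum_{i\equiv p}w_i(1-m_{i,s}^2),
 \qquad
 a_{(p,s,2)}=4\sigma_p(1-\sigma_p)\big(1-(m^*_{1-p,s})^2\big).
\]
Note that $a_\xi\le1$ and $\sum_iq_i^2\le1$. Put $e_i=(\sum_sm_{i,s}^2)^{1/2}$. By \eqref{eq:sums} and Cauchy--Schwarz,
\begin{equation}\label{eq:ratio}
 w_{i+1}\le\tfrac34w_{i-1}+e_i\qquad(i\ge3).
\end{equation}

Conversely, if $w_{i+1}\le\frac34w_{i-1}$, then $\omega^i$ can be chosen so that $e_i=0$. Give it coordinate sum $8$ in role $i+1$, sum $-6$ on a part of role $i-1$ of weight $\frac43w_{i+1}$, and sum $0$ elsewhere. Then choose it uniformly among the vectors with that sum.

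This allows the following \emph{replacement after $t$}, for $t\ge3$. Redistribute the weight of the roles $0,1,t+1,t+2,\dots$ among these roles, within each sort, so that $w_{i+1}\le\frac34w_{i-1}$ for all $i\ge t$. The bounds \eqref{eq:sums} on $\omega^*$, and on $\omega^i$ for $i<t$, do not distinguish these roles, so we keep those vectors. For $i\ge t$, choose $\omega^i$ as above if $w_i>0$, and let it be the all-ones vector otherwise. Afterwards $w_ie_i^2=0$ for all $i\ge t$, and no $a_\xi$ has decreased. The replacement that empties all roles above $t$ is called \emph{truncation at $t$}.

\begin{lemma}\label{lem:decay}
If $\val(\mu)>1$, then there is a weighting of at least the same value with
\[
 \sigma_0,\sigma_1\le\tfrac35,\qquad w_2,w_3\le\tfrac1{20},\qquad w_{i+1}\le\tfrac45w_{i-1}\quad(i\ge3).
\]
\end{lemma}

\begin{proof}
Let $z$ be the geometric mean of the $z_h$. Then $M\le(4z(1-z))^{40}$ and $E\le z^{80}$. If $z\ge\frac34$, then $(4z(1-z))^2\le4z^2(1-z)\le1-z^4$, so $\val(\mu)\le M+E\le1$. Hence $z<\frac34$ and $M>1-E>\frac12$. Since $E\le4^8z^{80}\tau_\xi$, we obtain
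\begin{equation}\label{eq:damp}
 E\le\kappa M\tau_\xi\quad\text{for every test }\xi,\qquad\text{where }\kappa=10^{-4}.
\end{equation}
Now $1<\val(\mu)\le1-M\tau_\xi(1-a_\xi)+E$ gives $a_\xi>1-\kappa$. The tests with $d=2$ yield $|1-2\sigma_p|\le0.01$ and $|m^*_{p,s}|\le0.01$. By \eqref{eq:sums}, we have $66w_i-2\le0.64$ for $i=2,3$, so $w_2,w_3\le\frac1{20}$.

We next arrange that
\begin{equation}\label{eq:reduced}
 \sum_{i\ge t}w_ie_i^2\le\kappa\sum_{i\ge t}q_i^2\qquad\text{for all }t\ge3.
\end{equation}
If this fails, truncate at the least $t$ for which it does. By \eqref{eq:damp} and $4\sigma_p\ge1$, the first term of \eqref{eq:value} gains at least $(E/\kappa)\sum_{i\ge t}w_ie_i^2$. The second loses at most $E\sum_{i\ge t}q_i^2$, so the value does not decrease. For smaller indices, the left side of \eqref{eq:reduced} drops by more than the right side. For the other indices, both sides become zero.

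Let $Q_t=(\sum_{i\ge t}q_i^2)^{1/2}$. By \eqref{eq:ratio}, $q_i\le\frac34q_{i-1}+w_ie_i$ for $i\ge3$. The triangle inequality and \eqref{eq:reduced} give
\[
 Q_t\le\tfrac34(q_{t-1}+Q_t)+\sqrt\kappa\,Q_t,
 \qquad\text{so}\qquad Q_t\le4q_{t-1}\quad(t\ge3).
\]
If $w_t>0$, then $w_te_t^2\le16\kappa w_{t-1}^2w_t^2$ gives $e_t\le0.04w_{t-1}$, and so $w_{t+1}\le\frac45w_{t-1}$. At the least $t\ge3$ with $w_t=0$ we have $Q_t=0$, so truncation at this $t$ loses nothing and completes the proof.
\end{proof}

\begin{proposition}\label{prop:interval}
We have $V(\{3\})>1$, and the numbers $V(A)$ are dense in $[1,V(\{3\})]$.
\end{proposition}

\begin{proof}
By \eqref{eq:value}, $V(\varnothing)=1$. Take $\mu(0_h)=\mu(1_h)=\frac14$, $\sigma_0=\sigma_1=\frac12$, $w_2=w_3=\frac1{33}$ and $w_4=\frac1{44}$, with the remaining weight in roles $0$ and $1$. Choose $\omega^*$ uniformly subject to equality in \eqref{eq:sums}, and choose $\omega^3,\omega^4$ as above. Then $M=1$ and every $a_\xi=1$, so $V(\{3\})>1$.

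For $t\ge3$ and $A\subseteq\{3,\dots,t-1\}$, we claim that
\begin{equation}\label{eq:carry}
 V(A\cup\{t\})\le V(A)+(4/5)^t
 \qquad\text{and}\qquad
 V(A\cup\{t\})\le V(A\cup\{t+1,t+2,t+3\}).
\end{equation}
Both right sides are at least $1$, so it suffices to consider weightings of $C_{A\cup\{t\}}$ as in Lemma~\ref{lem:decay}. These satisfy $q_t^2\le(4/5)^t$, which gives the first inequality.

For the second, apply the replacement after $t+1$ with $w_{i+1}=\frac34w_{i-1}$ for $i=t+1,t+2,t+3$, and with all later roles empty. There is enough room for this: in each sort, the roles $i\ge2$ need total weight at most $\frac1{20}\sum_{n\ge0}(4/5)^n=\frac14<1-\sigma_p$. Afterwards,
\[
 q_{t+1}^2+q_{t+2}^2+q_{t+3}^2=\Big(\frac9{16}+\frac{81}{256}+\frac{729}{4096}\Big)q_t^2\ge q_t^2 .
\]
This proves \eqref{eq:carry}.

We finish with the usual greedy argument for subsums of a series. Fix $y$ with $1<y<V(\{3\})$. Starting from $A=\varnothing$, consider $t=3,4,\dots$ in turn, and add $t$ to $A$ if $V(A\cup\{t\})\le y$. The number $3$ is rejected. By the second inequality in \eqref{eq:carry}, a rejection is never followed by three consecutive acceptances, so infinitely many $t$ are rejected. At each of them, the first inequality gives $y-(4/5)^t<V(A)\le y$.
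\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bottom}]
Join $C_A$ with $r-84$ copies of $K^1$. The result is tame by Proposition~\ref{prop:mult}, and its Lagrangian is $V(A)r!/r^r$ by \eqref{eq:padded}. Now apply Proposition~\ref{prop:interval} and Lemma~\ref{lem:tame}.
\end{proof}

\begin{corollary}\label{cor:small}
There is an absolute constant $k$ with the following property. For $j\ge0$ and $r>k+j$, the Lagrangians of the $r$-uniform padded systems with $j$ pairwise disjoint transversals are dense in $[r!/r^r,e^{-k-j}]$.
\end{corollary}

\begin{proof}
Joins of a fixed large number of systems $C_A$ have a fixed uniformity $k$, and their values are dense in $[1,e]$. Join them with $K^z$ and with $r-k-z$ copies of $K^1$, where $1\le z\le r-k-j$. Put $g(z)=z^z/z!$. By \eqref{eq:padded}, the resulting Lagrangians are dense in $[g(z)/g(r),\,eg(z)/g(r)]$. Since $g(z+1)<eg(z)$, consecutive intervals overlap, and $g(r-k-j)/g(r)\ge e^{-k-j}$.
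\end{proof}

\section{Cliques and large densities}\label{sec:large}

Let $k$ be as in Corollary~\ref{cor:small}, and let $r$ be large. For positive integers $j,b,m$, put
\[
 a=b+2m+2,\qquad \epsilon=(8rb/j^2)^b,\qquad\theta=e^{-k-j}.
\]
We call $(j,b,m)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
 12a\le j\le \frac r2,\qquad 2r^{2m}\epsilon\le1,\qquad
 \frac{2\,a!\,(r-a)!}{(r-a)^{r-a}}\le\theta\le\frac1r .
\end{equation}
Until the final proof, fix an admissible triple and an integer $T>r$ with $\lambda_{T-1}\ge1/r$. Put
\[
 \zeta=\epsilon(4r^4/T)^m\qquad\text{and}\qquad\eta_T=2r\zeta .
\]

\subsection{Interpolating between cliques}

Let $S$ be an $r$-graph on $[T]$, and let $J$ be an $(r-a)$-uniform padded system with $j$ disjoint transversals. The $r$-graph $H(S,J)$ has vertex set $W\sqcup(\{2,\dots,T\}\times V(J))$, where $W$ is infinite. The vertices of $W$ have \emph{colour} $1$, and $(i,v)$ has colour $i$. There are two kinds of edges.
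\begin{itemize}
\item A \emph{rainbow} edge is an $r$-set whose colours form an edge of $S$.
\item A \emph{special} edge consists of $a$ vertices of $W$ and $r-a$ other vertices whose second coordinates form an edge of $J$.
\end{itemize}
Forgetting the colours outside $W$ maps the special edges to the padded system $\hat J$, the join of $J$ with the complete $a$-graph on $W$. Writing $x_e=\prod_{i\in e}x_i$, we have $\Lambda(H(S,J))=\Phi(S,\Lambda(J))$, where
\[
 \Phi(S,y)=\max_x\Big\{r!\sum_{e\in S}x_e+y\binom ra x_1^a(1-x_1)^{r-a}\Big\}
\]
and $x$ ranges over the weightings of $[T]$.

\begin{lemma}\label{lem:cover}
The numbers $\Lambda(H(S,J))$ are dense in $[\lambda_{T-1},\lambda_T+\theta T^{-a}]$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:small} and continuity, they are dense in $[\Phi(S,\theta/2),\Phi(S,\theta)]$ for every $S$. Moreover, $\Phi(\varnothing,\theta/2)\le\lambda_{T-1}$, and the uniform weighting gives $\Phi(K^r_T,\theta)\ge\lambda_T+\theta T^{-a}$. It therefore suffices to prove that
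\[
 \Phi(S',\theta/2)\le\Phi(S,\theta)
\]
whenever $S$ and $S'=S\cup\{e\}$ are consecutive initial segments of the colex order.

Let $x$ attain $\Phi(S',\theta/2)$, and put $P=\sum_{f\in S'}x_f$. We may assume that $P>0$. The derivatives $\partial_iP$ with $i\ge2$ and $x_i>0$ are all equal. Their common value is at least $\sum_{i\ge2}x_i\partial_iP\ge(r-1)P$. Since $x_i\partial_iP\le P$, we get $x_i\le1/(r-1)\le a/r$ for $i\ge2$.

Suppose that $x_i>x_1$. Exchanging these two weights does not decrease $P$, because $S'$ is left-compressed. It increases the second term of $\Phi$, because $x^a(1-x)^{r-a}$ increases on $[0,a/r]$. This is impossible, so $x_1$ is the largest weight. Applying AM--GM to $r-a$ vertices of $e\setminus\{1\}$, and then using \eqref{eq:adm}, we get
\[
 r!\,x_e\le r!\,x_1^a\Big(\frac{1-x_1}{r-a}\Big)^{r-a}\le\frac\theta2\binom rax_1^a(1-x_1)^{r-a}.
\]
The required inequality follows.
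\end{proof}

\subsection{Thick and thin edges}

Two edges are \emph{close} if they share at least $r-a+2$ vertices. The \emph{clusters} of an $r$-graph are the classes of edges under the transitive closure of this relation, each viewed as an $r$-graph without isolated vertices. A cluster and its edges are \emph{thin} if the cluster has $j$ disjoint transversals, and \emph{thick} otherwise. Let $\Gamma(G)$ be the graph on $V(G)$ formed by the pairs covered by thick edges.

\begin{lemma}\label{lem:thick}
Let $G$ be a finite $r$-graph with $\Lambda(G)>\lambda_{T-1}+\eta_T$ that has an optimal weighting $x$ of full support. Then $\Gamma=\Gamma(G)$ is connected, and every vertex lies in a copy of $K_T$ in $\Gamma$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(G)$. Neighbourhoods and cliques refer to $\Gamma$. Let $Y=(Y_1,\dots,Y_r)$ consist of independent samples from $x$, and let $\Pr_u$ denote probability conditioned on $Y_1=u$. By optimality, $\Pr_u[Y\text{ is an edge}]=\Lambda$ for every $u$.

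We first bound the probability of thin edges. Let $R\subseteq\{2,\dots,r\}$ have at most $2m$ elements, and let $\calE$ be an event on which $Y$ is a thin edge. Suppose that, for each $b$-set $D\subseteq\{2,\dots,r\}\setminus R$, we have an event $\calP_D\supseteq\calE$ that does not depend on the entries in $D$. We claim that
\begin{equation}\label{eq:thin}
 \Pr\nolimits_u[\calE]\le\epsilon\max_D\Pr\nolimits_u[\calP_D].
\end{equation}
Fix $j$ disjoint transversals in each thin cluster. When $Y$ is a thin edge, call a position \emph{light} if its entry lies in a chosen transversal of its cluster that has weight at most $2/j$. At least $j/2$ positions are light, and at least $j/3$ of these lie outside $R\cup\{1\}$.

Given the entries outside $D$, all edges containing them lie in one cluster, and the transversals that they miss are determined. So the conditional probability that $Y$ is a thin edge and all positions in $D$ are light is at most $b!(2/j)^b$. Summing over $D$ gives
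\[
 \binom{\lceil j/3\rceil}b\Pr\nolimits_u[\calE]\le\binom rb\,b!\Big(\frac2j\Big)^b\max_D\Pr\nolimits_u[\calP_D].
\]
This implies \eqref{eq:thin}, since $b\le j/12$.

In particular, $\Pr_u[Y\text{ is a thin edge}]\le\epsilon$. Hence $x(N(u))^{r-1}\ge\Lambda-\epsilon>2^{1-r}$. Any two neighbourhoods therefore meet, and $\Gamma$ is connected.

Now fix a vertex $v$. Let $U$ be either $V(G)$ or $N(v)$, and let $\calU$ be the event that $Y_2,\dots,Y_r\in U$. We claim that, for every $u$,
\begin{equation}\label{eq:exchange}
 \Pr\nolimits_u[\calU,\ Y\text{ is an edge}]\le\Pr\nolimits_u[\calU,\ Y\text{ is a clique}]+\zeta .
\end{equation}
Thick edges are cliques, so this holds for $T\le4r^4$, where $\epsilon\le\zeta$. Assume that $T>4r^4$. Applying \eqref{eq:thin} with $R=\{2\}$ and $\calP_D=\{Y_2\notin N(u)\}$ gives
\[
 (1-\epsilon)\big(1-x(N(u))\big)\le1-\Lambda\le r^2/T.
\]
Thus the complement of every neighbourhood has weight at most $\nu=2r^2/T$, and $r^2\nu\le\frac12$.

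Consider families of pairs of positions such that the two entries in each pair are equal or nonadjacent, and different pairs meet at most in position $1$. By \eqref{eq:thin} and a union bound, the probability that $Y$ is a thin edge with such a family of size $m$ is at most $r^{2m}\epsilon\nu^m\le\zeta$. If there is no family of size $m$, then a maximal family yields a $2m$-set $R\subseteq\{2,\dots,r\}$ such that the entries outside $R$ form a clique.

Fix $R$, and let $\calE$ be the event that $\calU$ holds, $Y$ is a thin edge, and the entries outside $R$ form a clique. Let $\calP_D$ be the event that the entries outside $R\cup D$ form a clique, are contained in a thin edge, and lie in $U$ apart from possibly $Y_1$. Given these entries, with probability at least $1-r^2\nu\ge\frac12$ the whole of $Y$ is a clique and $\calU$ holds. Such a $Y$ is not a thick edge, because $|R\cup D|=a-2$ and it would be close to a thin edge. By \eqref{eq:thin},
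\[
 \Pr\nolimits_u[\calE]\le2\epsilon\Pr\nolimits_u[\calU,\ Y\text{ is a clique but not a thick edge}].
\]
There are at most $r^{2m}$ sets $R$, and $2r^{2m}\epsilon\le1$. Summing over $R$ and adding the thick edges proves \eqref{eq:exchange}.

We finish by symmetrization. Put $w=1-x(N(v))$. Using \eqref{eq:exchange} for both choices of $U$, we obtain
\begin{align*}
 \Lambda&\le\Pr[Y\text{ is an edge inside }N(v)]+rw\Lambda\\
 &\le\Pr[Y\text{ is a clique inside }N(v)]+rw\Pr\nolimits_v[Y\text{ is a clique}]+(r+1)\zeta .
\end{align*}
The first two terms in the last line add up to the probability of a clique after all the weight outside $N(v)$ is moved to $v$. If $v$ lay in no $K_T$, then $N(v)\cup\{v\}$ would span a $K_T$-free graph. Zykov's theorem would give $\Lambda\le\lambda_{T-1}+\eta_T$, a contradiction.
\end{proof}

\subsection{Tameness and the full interval}

\begin{proposition}\label{prop:large}
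If $H=H(S,J)$ satisfies $\Lambda(H)\ge\lambda_{T-1}+\eta_T$, then $H$ is tame.
\end{proposition}

\begin{proof}
Suppose that $\phi:G_1\times\dots\times G_h\to H$ is a homomorphism and that $\Lambda(G_i)>\Lambda(H)$ for all $i$. Then $h\ge2$. Restrict each $G_i$ to the support of an optimal weighting, so that Lemma~\ref{lem:thick} applies to $\Gamma_i=\Gamma(G_i)$. Let $f$ assign to each vertex of the product the colour of its image.

We first show that $f$ is a proper colouring of the graph $\Gamma_1\times\dots\times\Gamma_h$. An edge of a product of two clusters is a bijection between two edges. Composing the bijection with a transposition gives a close edge. So does replacing one of the two edges by a close one, while keeping the bijection on the common vertices. Hence a product of clusters forms a single cluster. By Lemma~\ref{lem:exact} and induction, it is thick if all its factors are thick.

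A rainbow edge has at most one vertex in $W$ and a special edge has $a$, so they are never close. The edges of a cluster therefore all map to edges of the same kind. A thick cluster has no homomorphism to $\hat J$, since $\hat J$ has $j$ disjoint transversals. So every product of thick clusters of $G_1,\dots,G_h$ maps to rainbow edges, and $f$ is proper.

We next show that $f$ depends on one coordinate. We use a standard observation, familiar from the work of Burr, Erd\H{o}s and Lov\'asz \cite{BEL}:
\begin{itemize}
\item[$(*)$] Let $g$ be a proper $T$-colouring of $K_T\times\Gamma$, where $\Gamma$ is connected. If $g(\cdot,u)$ is a bijection for one $u$, then $g(\cdot,u)$ is the same for all $u$.
\end{itemize}
Indeed, for a neighbour $u'$ of $u$, the only colour available at $(v,u')$ is $g(v,u)$.

Choose $T$-cliques $L_i\subseteq\Gamma_i$. By the Greenwell--Lov\'asz theorem, we may assume that $f$ depends only on the first coordinate on $L_1\times\dots\times L_h$. Fix a $T$-clique $L^*$ in $L_2\times\dots\times L_h$, and let $L$ be any $T$-clique of $\Gamma_1$. On $L\times L_2\times\dots\times L_h$, the colouring again depends on one coordinate. If this were not the first, then $f(v,\cdot)$ would be a bijection on $L^*$ for $v\in L$. By $(*)$ the same would hold for $v\in L_1$, which is false.

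The graph $\Gamma_2\times\dots\times\Gamma_h$ is connected, because its factors are connected and contain triangles. By $(*)$ again, $f(v,\cdot)$ is constant for every $v\in L$. The $T$-cliques cover $V(G_1)$, so $f(v,u)=c(v)$ for some map $c:V(G_1)\to[T]$.

It follows that every edge of $G_1$ either has colours forming an edge of $S$, or has exactly $a$ vertices of colour $1$. Let $G'$ be a connected component of the $r$-graph formed by the edges of the second kind. Let $B$ be a product of thick clusters of $G_2,\dots,G_h$. All edges of $G'\times B$ map to special edges, so $\phi$ induces a homomorphism $G'\times B\to\hat J$. Since $B\nrightarrow\hat J$, Proposition~\ref{prop:mult} gives a homomorphism $\psi:G'\to\hat J$ with $\psi(v)\in W$ exactly when $c(v)=1$.

Do this for every component, and extend $\psi$ arbitrarily to $V(G_1)$ subject to the last condition. Send $v$ to $\psi(v)$ if $c(v)=1$, and to $(c(v),\psi(v))$ otherwise. This is a homomorphism $G_1\to H$, contradicting $\Lambda(G_1)>\Lambda(H)$.
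\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Pi=\overline{\Pi_1^{(r)}}$. By the theorem of Erd\H{o}s \cite{Erdos}, we have $0\in\Pi\subseteq\{0\}\cup[r!/r^r,1]$. Corollary~\ref{cor:small} with $j=0$, Proposition~\ref{prop:mult} and Lemma~\ref{lem:tame} give $[r!/r^r,e^{-k}]\subseteq\Pi$.

Put $T_0=\lceil r^2/(3k)\rceil$. As $r\to\infty$, both $\lambda_{T_0-1}$ and $\lambda_{T_0}$ tend to $e^{-3k/2}$. For large $r$ we therefore have $1/r\le\lambda_{T_0-1}<\lambda_{T_0}\le e^{-k}$. Since $\lambda_T\to1$ as $T\to\infty$, it remains to show that $[\lambda_T,\lambda_{T+1}]\subseteq\Pi$ for all $T\ge T_0$.

For every admissible triple and every $T\ge T_0$, Lemmas~\ref{lem:tame} and~\ref{lem:cover} and Proposition~\ref{prop:large} give
\begin{equation}\label{eq:window}
 [\lambda_{T-1}+\eta_T,\ \lambda_T+\theta T^{-a}]\subseteq\Pi .
\end{equation}
We use two triples. For both, $a!\,(r-a)!/(r-a)^{r-a}=e^{-r+o(r)}$, and the bounds on $\epsilon$ below show that they are admissible for large $r$.

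First take $(j,b,m)=(\lceil r^{2/3}\rceil,100,3)$. Then $a=108$ and $\epsilon=O(r^{-33})$, so $\eta_T\le T^{-3}$. On the other hand, $\lambda_T-\lambda_{T-1}\ge\lambda_T/T^2\ge T^{-3}$. Hence \eqref{eq:window} gives
\[
 [\lambda_T,\lambda_T+\gamma_T]\subseteq\Pi,
 \qquad\text{where }\gamma_T=e^{-k-\lceil r^{2/3}\rceil}\,T^{-108}.
\]

Next take $(j,b,m)=(\lfloor r/4\rfloor,\lceil r^{3/4}\rceil,108)$. Then $\epsilon\le e^{-2b}$, so $\eta_{T+1}\le e^{-b}T^{-108}\le\gamma_T$. Applying \eqref{eq:window} with $T+1$ gives $[\lambda_T+\gamma_T,\lambda_{T+1}]\subseteq\Pi$. All of these estimates hold once $r$ exceeds an absolute constant, independently of $T$. This completes the proof.
\end{proof}

\section*{Declaration on the use of AI}
This paper was written by an AI system. Its proofs have not been refereed or formally verified.

\begin{thebibliography}{99}
\small

\bibitem{ADLY} J. Ai, L. Ding, H. Liu and H. Yang. Tree suspensions and transfer functions for single degree Tur\'an spectra. arXiv:2607.06518, 2026.

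\bibitem{BTjump} R. Baber and J. Talbot. Hypergraphs do jump. \emph{Combin. Probab. Comput.} 20 (2011), 161--171.

\bibitem{BTnew} R. Baber and J. Talbot. New Tur\'an densities for 3-graphs. \emph{Electron. J. Combin.} 19(2) (2012), P22.

\bibitem{BS} W. G. Brown and M. Simonovits. Digraph extremal problems, hypergraph extremal problems, and the densities of graph structures. \emph{Discrete Math.} 48 (1984), 147--162.

\bibitem{BEL} S. A. Burr, P. Erd\H{o}s and L. Lov\'asz. On graphs of Ramsey type. \emph{Ars Combin.} 1 (1976), 167--190.

\bibitem{CS1} D. Conlon and B. Sch\"ulke. Hypergraphs accumulate. arXiv:2405.08239, 2024.

\bibitem{CS2} D. Conlon and B. Sch\"ulke. Hypergraphs accumulate infinitely often. arXiv:2506.03080, 2025.

\bibitem{Erdos} P. Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} 2 (1964), 183--190.

\bibitem{ESim} P. Erd\H{o}s and M. Simonovits. A limit theorem in graph theory. \emph{Studia Sci. Math. Hungar.} 1 (1966), 51--57.

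\bibitem{ES} P. Erd\H{o}s and A. H. Stone. On the structure of linear graphs. \emph{Bull. Amer. Math. Soc.} 52 (1946), 1087--1091.

\bibitem{FPRT} P. Frankl, Y. Peng, V. R\"odl and J. Talbot. A note on the jumping constant conjecture of Erd\H{o}s. \emph{J. Combin. Theory Ser. B} 97 (2007), 204--216.

\bibitem{FR} P. Frankl and V. R\"odl. Hypergraphs do not jump. \emph{Combinatorica} 4 (1984), 149--159.

\bibitem{GRS} B. Gillott and B. Randall Shaw. A note on hypergraph non-jumps. arXiv:2612.05804, 2026.

\bibitem{GL} D. Greenwell and L. Lov\'asz. Applications of product colouring. \emph{Acta Math. Acad. Sci. Hungar.} 25 (1974), 335--340.

\bibitem{HLLMZ} J. Hou, H. Li, X. Liu, D. Mubayi and Y. Zhang. Hypergraphs with infinitely many extremal constructions. \emph{Discrete Anal.} (2023), Paper No. 18.

\bibitem{LL} H. Li and X. Liu. A single $3$-graph with infinite stability number. arXiv:2605.21877, 2026.

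\bibitem{LLturing} H. Li and X. Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295, 2026.

\bibitem{LLuniform} H. Li and X. Liu. On possible Tur\'an densities under general uniformity conditions. arXiv:2610.07049, 2026.

\bibitem{LM} X. Liu and D. Mubayi. The number $4/9$ is a non-jump for $3$-graphs. arXiv:2605.13567, 2026.

\bibitem{LP} X. Liu and O. Pikhurko. Intervals of hypergraph Tur\'an densities. arXiv:2605.25914, 2026.

\bibitem{Pik} O. Pikhurko. On possible Tur\'an densities. \emph{Israel J. Math.} 201 (2014), 415--454.

\bibitem{XY} Y. Xiao and H. Yang. Prescribed number fields in single degree Tur\'an spectra. arXiv:2611.41011, 2026.

\bibitem{Zykov} A. A. Zykov. On some properties of linear complexes. \emph{Mat. Sbornik N.S.} 24(66) (1949), 163--188.

\end{thebibliography}
\end{document}
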